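\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoI}{Theorem}
\newtheorem{propI}{Proposition}
\newtheorem{corI}{Corollary}
\newtheorem{remI}{Remark}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\uu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\PP}{\mathfrak P}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dom}{\operatorname{dom}}

\title[Artin approximation for quasianalytic equations]
{Artin approximation and Noetherian extensions of quasianalytic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any countable set of functions from a quasianalytic class lies
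in a quasianalytic class whose local rings are Noetherian in every dimension,
and in which the theorems of Artin and P\l oski hold for arbitrary systems of
equations. It follows that, in any quasianalytic class, every formal solution
of a system is the Taylor series of a smooth solution. We also show that
Noetherianity and Artin approximation are equivalent properties of a
quasianalytic class. The proofs use standard bases with parameters, the
adjunction of generic solutions of linear equations, and an induction on height
which replaces Weierstrass division.
\end{abstract}

\subjclass[2020]{Primary 26E10, 13B40; Secondary 03C64, 13E05, 13P10}
\keywords{Quasianalytic classes, Artin approximation, Noetherianity, generic
standard bases}

\maketitle

\section*{Introduction and motivations}

M.~Artin \cite{artin} proved that a formal solution of a system of analytic
equations $G(x,y)=0$ can be approximated to any order by convergent solutions.
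A.~P\l oski \cite{ploski} showed that it is even a formal specialization of a
convergent family of solutions. J.-C.~Tougeron \cite{tou76} showed that, in the
real case, it is the Taylor series of a smooth solution. These theorems rest on
Weierstrass division. The theorem of D.~Popescu \cite{popescu} does not, but it
concerns polynomial equations over a ring already known to be Noetherian. Our
subject is the case of quasianalytic equations.

The main examples of quasianalytic classes are the quasianalytic
Denjoy--Carleman classes closed under differentiation and, by C.~Miller
\cite{miller}, the smooth functions locally definable in a polynomially bounded
o-minimal structure. Their geometry is well understood. E.~Bierstone and
P.~D.~Milman \cite{bm04} established resolution of singularities for them, and
J.-P.~Rolin, P.~Speissegger and A.~J.~Wilkie \cite{rsw} established
o-minimality. Weierstrass division and preparation, however, fail as soon as
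the class contains a non-analytic function (C.~L.~Childress \cite{childress};
see \cite{es,pr} for general classes).

Whether quasianalytic local rings are Noetherian is a question that goes back
to Childress (see \cite[\S6]{bm04} and \cite[\S3.6]{thilliez}). It amounts to
the linear case of Artin approximation. A.~Belotto da Silva and A.~Kiro
\cite{bk} recently gave counterexamples among Denjoy--Carleman classes, as well
as a class whose ring of germs in two variables is Noetherian. Thus Artin's
theorem is false if the solutions must stay in the class of the equations.

A.~Belotto da Silva, I.~Biborski and E.~Bierstone \cite{bbb} allow the solution
to lie in a larger quasianalytic class. They prove that a formal solution of a
nonzero equation in \emph{one} unknown is then realized, which covers membership
in a principal ideal. For \emph{linear} systems, the division theorem of
Bierstone and Milman \cite{bm17} provides smooth solutions, and Bierstone,
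J.-B.~Campesato and Milman \cite{bcm} provide definable solutions of each finite
differentiability class. Neither result gives quasianalytic solutions.

This leaves the following problem. Can a formal solution of a quasianalytic
system in several unknowns be approximated by solutions which lie, together with
the equations, in some quasianalytic class? To our knowledge this was open even
for the equation $g_1y_1+g_2y_2=f$, and for nonlinear systems the existence of a
smooth solution was open too. We answer both questions affirmatively. Moreover,
a single enlargement of the class generated by the data makes all its local
rings Noetherian and provides these approximations for all its systems.

\smallskip\noindent
{\bf Note.} All functions are real valued, and ``smooth'' means $C^\infty$.
A function vanishes to order $N$ at a point if its derivatives of order $<N$
vanish there. ``Definable'' allows real parameters.

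\section{Statement of the main results}

A \emph{class} $\Q$ assigns an algebra $\Q(U)\subset C^\infty(U)$ to each open
set $U$ of each $\R^n$. We require that membership be a local property, that
$\Q$ contain the polynomials, and that it be closed under composition, implicit
functions, and division by a coordinate $x_i-a$ whenever the quotient is smooth.
A class is then closed under differentiation. It is \emph{quasianalytic} if each
of its germs with zero Taylor series is zero. These are the axioms of
\cite{bm04,bbb}. In that case we identify a germ with its Taylor series, and we
write $\Q_n\subset\R[[x]]$, $x=(x_1,\dots,x_n)$, for the ring of germs at $0$.

For a set $\Sigma$ of smooth functions, $\langle\Sigma\rangle$ denotes the
smallest class containing $\Sigma$. Such a class is \emph{countably generated}
if $\Sigma$ can be taken countable. A \emph{system} of class $\Q$ is a finite
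tuple $G(x,y)$ of germs of class $\Q$ at a point $(0,y_0)$, where $y$ is a tuple
of unknowns. A \emph{formal solution} is a tuple $\hat y$ in $\R[[x]]$ with
$\hat y(0)=y_0$ and $G(x,\hat y)=0$.

\begin{theoI}\label{t}
Every countably generated quasianalytic class is contained in a countably
generated quasianalytic class $\Q$ with the following properties, for all $n$.
\begin{description}
\item[(i)] The ring $\Q_n$ is Noetherian.
\item[(ii)] For every system $G$ of class $\Q$, every formal solution $\hat y$
and every $m\ge1$, there is a tuple $y$ in $\Q_n$ such that $G(x,y(x))=0$ and
$y\equiv\hat y \bmod (x)^m$.
\item[(iii)] For every such $G$ and $\hat y$, there are a map germ $Y(x,z)$ of
class $\Q$ at $(0,0)$ and a tuple $\hat z$ in $(x)\R[[x]]$ such that
\[G(x,Y(x,z))=0\qquad\text{and}\qquad \hat y=Y(x,\hat z).\]
\end{description}
\end{theoI}

\begin{remI}\label{r}
\begin{itemize}
\item[(a)] The initial class may contain a nowhere analytic function. We know of
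no earlier example of a non-analytic quasianalytic class which is Noetherian in
all dimensions.
\item[(b)] The enlargement cannot be omitted, in view of \cite{bk} (see
Section~\ref{s:first}).
\item[(c)] Countability is needed for a Baire category argument. We do not prove
that an arbitrary quasianalytic class lies in a single Noetherian one, and we
obtain no Denjoy--Carleman bounds for the solutions. For a given system,
countability is no restriction (Corollary~\ref{c1}).
\end{itemize}
\end{remI}

The next result reduces the theorem to a special linear problem. It involves
neither countability nor an enlargement.

\begin{propI}\label{p}
For any quasianalytic class $\Q$, each of the properties {\bf (i)}, {\bf (ii)},
{\bf (iii)}, required for all $n$, is equivalent to:
\begin{description}
\item[(Div)] for all $n$, if $g_1,\dots,g_c\in\Q_n$ form a regular sequence in
the maximal ideal of $\R[[x]]$, then $\Q_n\cap(g)\R[[x]]=(g)\Q_n$.
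\end{description}
\end{propI}

For an arbitrary class, we obtain the answers to the two questions of the
introduction.

\begin{corI}\label{c1}
Let $G$ be a system in any quasianalytic class, and let $\Sigma$ be a countable
set of functions of that class.
\begin{itemize}
\item[(a)] There is a quasianalytic class containing $G$ and $\Sigma$ in which
every formal solution of $G=0$ is approximated to every order by solutions.
\item[(b)] Every formal solution of $G=0$ is the Taylor series of a smooth
solution.
\end{itemize}
\end{corI}

As an application, Bernstein's functional equation becomes available with
quasianalytic coefficients.

\begin{corI}\label{c2}
Let $\Q$ be as in Theorem~\ref{t}, let $0\ne f\in\Q_n$, and let $b(s)$ be the
Bernstein--Sato polynomial of the Taylor series of $f$. Then
$b(s)f^s=P\cdot f^{s+1}$ for some differential operator $P$ with coefficients in
$\Q_n[s]$.
\end{corI}

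Section~\ref{s:first} contains the easy implications of Proposition~\ref{p} and
derives the corollaries. Section~\ref{s:param} recalls the results we use and
studies formal division in families. In Section~\ref{s:adj} we solve one
instance of {\bf (Div)} by enlarging the class. In Section~\ref{s:all} we solve
all instances in countably many steps. Section~\ref{s:ploski}, which uses only
Lemma~\ref{l:rank} from the preceding sections, proves that {\bf (Div)} implies
{\bf (iii)}.

\section{First proofs}\label{s:first}

\begin{proof}[Proof of {\bf (iii)} $\Rightarrow$ {\bf (ii)} $\Rightarrow$
{\bf (i)} $\Rightarrow$ {\bf (Div)}]
For the first implication, replace $\hat z$ by its Taylor polynomial of degree
$m$. Applying {\bf (ii)} to $f-\sum g_iy_i=0$ gives $\Q_n\cap I\R[[x]]=I$ for
every finitely generated ideal $I\subset\Q_n$. Hence increasing chains of such
ideals are stationary, which gives {\bf (i)}. Finally, division by coordinates
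shows that the maximal ideal of $\Q_n$ is $(x)$ and that the completion of
$\Q_n$ is $\R[[x]]$. So {\bf (i)} implies {\bf (Div)} by Krull's intersection
theorem.
\end{proof}

In the rest of this section we assume Theorem~\ref{t} and Proposition~\ref{p}.

\begin{proof}[Proof of Corollary~\ref{c1}]
The class generated by $\Sigma$ and representatives of $G$ lies in the given
class, so it is quasianalytic. Apply Theorem~\ref{t} to it. Then {\bf (ii)}
gives (a). For (b), take $Y$ and $\hat z$ as in {\bf (iii)}. By Borel's lemma,
$\hat z$ is the Taylor series of a smooth germ $z$, and $Y(x,z(x))$ is the
required solution.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c2}]
By J.-E.~Bj\"ork \cite{bjork}, the Taylor series of $f$ has a nonzero
Bernstein--Sato polynomial. Thus $b(s)f^s=\hat P\cdot f^{s+1}$ for a finite sum
$\hat P=\sum\hat p_{\alpha j}s^j\partial^\alpha$ with
$\hat p_{\alpha j}\in\R[[x]]$. Let $d\ge1$ bound its order, and write
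$\partial^\alpha f^{s+1}=\pi_\alpha(s)f^{s+1-d}$ with $\pi_\alpha\in\Q_n[s]$.
The equation reads $\sum\hat p_{\alpha j}s^j\pi_\alpha(s)=b(s)f^{d-1}$.
Comparing powers of $s$ gives a finite linear system of class $\Q$, to which
{\bf (ii)} applies.
\end{proof}

\begin{proof}[Proof of Remark~\ref{r}(b)]
Take a non-Noetherian class from \cite{bk}. By Proposition~\ref{p}, it contains
germs $f,g_1,\dots,g_c$ which violate {\bf (Div)}. They violate it also in the
class they generate, which is therefore not Noetherian.
\end{proof}

\section{Formal division with parameters}\label{s:param}

\subsection{Results used}
Let $\Q$ be a quasianalytic class, and let $\R_\Q$ be the expansion of the real
field by the restrictions of its functions to compact boxes in their domains.
We use the following four theorems.

\begin{itemize}
\item[(F1)] \cite[\S5]{rsw}; see also \cite[\S1]{bcm}. The structure $\R_\Q$ is
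o-minimal and polynomially bounded. In particular, a definable function of one
variable which is $O(|s-s_0|^l)$ for every $l$ vanishes near $s_0$.
\item[(F2)] \cite[Theorem 6.1]{bm04}. A decreasing sequence of subsets of $U$,
each the common zero set of finitely many elements of $\Q(U)$, is stationary
near any compact subset of $U$.
\item[(F3)] \cite[Theorem 1.1]{bm17}. Let $A$ be a matrix over $\Q(U)$ and $f$ a
smooth vector on $U$. If $Av=f$ has a formal solution at every point of $U$,
then it has a smooth solution on $U$.
\item[(F4)] \cite[Theorem 1.3]{bcm}. Let $A$ and $f$ be a matrix and a vector of
functions on $\R^n$, definable in $\R_\Q$ and not necessarily continuous. If
$Av=f$ has a smooth solution, then for each $m\in\N$ it has a definable $C^m$
solution.
\end{itemize}

The following elementary observation will serve three times.

\begin{lem}\label{l:rank}
Let $\qq$ be a prime ideal of a ring $R$, and let $(\partial_j)$ be a family of
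derivations of $R$. Suppose that the matrix
$(\partial_j\varphi)_{\varphi\in\qq,\,j}$ has finite rank $r$ modulo $\qq$.
Choose $\varphi_1,\dots,\varphi_r\in\qq$ and $\partial_1,\dots,\partial_r$ with
$\delta=\det(\partial_i\varphi_k)\notin\qq$. Then there are derivations
\[\theta_j\in\delta\partial_j+R\partial_1+\dots+R\partial_r\]
which annihilate $\varphi_1,\dots,\varphi_r$ and preserve $\qq$.
\end{lem}

\begin{proof}
Let $\theta_j\psi$ be the Jacobian determinant of
$(\varphi_1,\dots,\varphi_r,\psi)$ with respect to
$(\partial_1,\dots,\partial_r,\partial_j)$. For $\psi\in\qq$ it is a minor of
size $r+1$, so it lies in $\qq$.
\end{proof}

\subsection{Generic standard bases}
At the generic point of an irreducible parameter set, formal division introduces
only powers of a single denominator, and so it can be specialized. This
technique is found in \cite{bm87} and, under the name of generic standard bases,
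in \cite[\S3]{bahloul}. We need it in the following form, where
$g\cdot v=\sum g_iv_i$.

\begin{lem}\label{l:sb}
Let $C$ be an $\R$-algebra which is a domain, and let
$f,g_1,\dots,g_c\in C[[x]]$. There are $0\ne h\in C$ and $v\in C_h[[x]]^c$ such
that, for every $\R$-algebra homomorphism $\pi:C_h\to\R$,
\[\pi(f)\in(\pi(g))\R[[x]]\iff\pi(f-g\cdot v)=0.\]
\end{lem}

\begin{proof}
Order $\N^n$ by total degree and then lexicographically. The initial exponent of
a nonzero series is the least exponent that occurs in it. By Dickson's lemma,
the set $\Delta$ of initial exponents of $I=(g)C[[x]]$ is a finite union of sets
$\alpha_j+\N^n$. Choose $G_j\in I$ with initial exponent $\alpha_j$, and let $h$
be the product of the initial coefficients of the $G_j$.

Hironaka's division algorithm (see \cite[\S2]{bcm}) writes any
$\phi\in C_h[[x]]$ as $\sum q_jG_j+\rho(\phi)$, with $q_j\in C_h[[x]]$ and no
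exponent of $\rho(\phi)$ in $\Delta$. It treats the terms in increasing order.
So each coefficient of $\rho(\phi)$ is a fixed finite $C_h$-linear combination
of coefficients of $\phi$.

We have $\rho(I)=0$. Indeed, suppose that $\phi\in I$ and $\rho(\phi)\ne0$.
Truncating the $q_j$ in high degree and multiplying by a power of $h$ gives an
element of $I$ with the same initial exponent as $\rho(\phi)$. This is
impossible.

Expressing the $G_j$ in terms of $g$ gives $v$ with $f-g\cdot v=\rho(f)$. Now
$\rho$ specializes to an $\R$-linear, $(x)$-adically continuous map $\rho_\pi$ on
$\R[[x]]$ with $\rho_\pi\pi=\pi\rho$. This map kills every $x^\alpha\pi(g_i)$,
hence the ideal $(\pi(g))$. That proves the direct implication, and the converse
is clear.
\end{proof}

\begin{lem}\label{l:strata}
Let $\Q$ be quasianalytic and let $W$ be a bounded open box. Let
$f(x,w),g_1(x,w),\dots,g_c(x,w)$ be of class $\Q$ near $\{0\}\times\overline W$.
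Then
\[E=\{w\in W: f(\cdot,w)\in(g(\cdot,w))\R[[x]]\}\]
is a finite union of submanifolds $\Lambda$ of class $\Q$, on each of which
$f=g\cdot v$ for some $v\in C^\infty(\Lambda)[[x]]^c$.
\end{lem}

\begin{proof}
Choose an open $W_1\supset\overline W$ such that $f$ and the $g_i$ expand in
$R[[x]]$, where $R=\Q(W_1)$. By (F2), the common zero sets in $W$ of subsets of
$R$ are the closed sets of a Noetherian topology, and each is defined by finitely
many functions. We prove the assertion for $E\cap Z$ by Noetherian induction on
the closed set $Z$. We may assume $Z$ irreducible, with prime ideal $\qq$.

Apply Lemma~\ref{l:rank} to $\qq$ and the partial derivatives. The $\theta_j$
span the tangent bundle of the manifold $M=\{\varphi=0,\ \delta\ne0\}$, which is
of class $\Q$. Hence the restriction to $M$ of any $\psi\in\qq$ is flat at the
points of $Z\cap M$. By quasianalyticity it vanishes near these points. So
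$Z\cap M=Z\smallsetminus\{\delta=0\}$ is open in $M$.

Apply Lemma~\ref{l:sb} to $C=R/\qq$. Multiply $h$ by $\delta$ and, if
$f-g\cdot v\ne0$, by the numerator of one of its nonzero coefficients. Then
$\Lambda=Z\smallsetminus\{h=0\}$ is a submanifold of class $\Q$. Either
$f=g\cdot v$ on $\Lambda$, or $\Lambda\cap E=\emptyset$. The induction hypothesis
applies to $Z\cap\{h=0\}$.
\end{proof}

\section{Construction of quasianalytic quotients}\label{s:adj}

An arbitrary smooth solution of $g\cdot v=f$ need not lie in any quasianalytic
class. We show that, for a regular sequence $g$, a generic one does. O.~Le~Gal
\cite{legal} proved the corresponding statement for a generic smooth function
subject to no equation. We describe a generated class by means of operators, as
in \cite{lgr,legal}.

\subsection{Operators}\label{s:op}
Fix a countable set $\Sigma$ of smooth functions, a compact box $K$ and an
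integer $q$. All boxes have nonempty interior. An \emph{operator} $\Phi$
associates a function $\Phi[v]$ to suitable maps $v:K\to\R^q$. This function is
defined on a compact box $I_\Phi$ with rational vertices. Operators are obtained
by finitely many applications of the following rules.
\begin{itemize}
\item[(a)] Take a polynomial with rational coefficients, an element of $\Sigma$
or a component of $v$, on a box in the interior of its domain.
\item[(b)] Form $\Phi_0[v](\Phi_1[v],\dots,\Phi_j[v])$, where
$\Phi_1,\dots,\Phi_j$ have the same box. This is defined when they map that box
into the interior of $I_{\Phi_0}$.
\item[(c)] If $I_\Phi=I\times J$ with $J$ an interval, form on $I\times J\times J$
the divided difference
\[(x,y,z)\mapsto\int_0^1\partial_y\Phi[v](x,z+\tau(y-z))\,d\tau.\]
\item[(d)] If $I_\Phi=I\times[\alpha,\beta]$, form on $I$ the solution $y(x)$ of
$\Phi[v](x,y)=0$. This is defined when $\partial_y\Phi[v]>0$ on $I_\Phi$ and
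$\Phi[v](x,\alpha)<0<\Phi[v](x,\beta)$ on $I$.
\end{itemize}
There are countably many operators.

Let $v$ be smooth, and regard its components as functions on the interior of $K$.
Then $\langle\Sigma,v\rangle$ consists of the functions which are locally of the
form $x\mapsto\Phi[v](x,w)$, with $w$ a fixed real vector and $(x,w)$ interior to
$I_\Phi$. Indeed, every class is closed under the four rules. Conversely, these
functions form a class: real constants are supplied by $w$, restrictions and
permutations of variables by (b), division by a coordinate by (c), and
reciprocals and implicit functions by (d), one unknown at a time.

\begin{lem}\label{l:op}
For each operator $\Phi$ there are integers $e,k\ge1$ with the following
properties.
\begin{itemize}
\item[(1)] $\Phi$ is defined on an open subset $\dom\Phi$ of $C^e(K)^q$, and is
continuous from $C^{e+l}$ to $C^{l+1}$ for all $l\ge0$. If $v_\lambda$ is a smooth
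finite-dimensional family in $\dom\Phi$, then $\Phi[v_\lambda](x)$ is smooth in
$(x,\lambda)$. It depends continuously on the family for the $C^\infty$
topologies.
\item[(2)] If $v_\lambda$ is a family in $\dom\Phi$ definable in
$\R_{\langle\Sigma\rangle}$, then $\Phi[v_\lambda](x)$ is definable in
$(x,\lambda)$.
\item[(3)] For $v\in\dom\Phi$ and $x\in I_\Phi$ there is a set $S=S(v,x)\subset K$
of at most $k$ points with the following property. Let $\tilde v$ range over the
$C^{e+l}$ elements of $\dom\Phi$ with the same $e$-jets as $v$ on $S$. Then the
$(l+1)$-jet of $\Phi[\tilde v]$ at $x$ is a polynomial function of the
$(e+l)$-jets of $\tilde v$ on $S$. In particular, $\Phi[\tilde v]$ and $\Phi[v]$
have the same $1$-jet at $x$. The polynomial dependence also holds for smooth
families $\tilde v_\lambda$ with $\tilde v_0$ as above, the jets now including
the variables $\lambda$, at $\lambda=0$.
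\end{itemize}
\end{lem}

\begin{proof}
We use induction on the construction of $\Phi$, carrying $\lambda$ along as extra
variables. We take $e=1$ in (a) and the maximum of the previous values in (b). We
raise $e$ by one in (c) and keep it in (d).

The conditions in (b) and (d) are open for the $C^1$ topology. Composition and
implicit functions are continuous in $C^{l+1}$, and (c) is continuous from
$C^{l+2}$ to $C^{l+1}$. This gives (1). The function in (c) is a difference
quotient where $y\ne z$ and a derivative where $y=z$. So all four rules preserve
definability, which gives (2).

For (a), assertion (3) is clear. For (b), take the union of the sets attached to
$\Phi_1,\dots,\Phi_j$ at $x$ and to $\Phi_0$ at $(\Phi_i[v](x))_i$. This last
point does not depend on $\tilde v$, and the chain rule applies. For (c), take
the sets attached to $(x,y)$ and $(x,z)$. The only possible denominators are
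powers of the constant $y-z$. For (d), take the set attached to $(x,y(x))$. Then
$\Phi[\tilde v](x,y(x))=0$, so by uniqueness the implicit function for $\tilde v$
has the same value at $x$. Its derivatives are polynomials in those of
$\Phi[\tilde v]$ and in $1/\partial_y\Phi[\tilde v](x,y(x))$, which does not
depend on $\tilde v$.
\end{proof}

\subsection{Generic adjunction}

\begin{prop}\label{p:gen}
Suppose that $\Q=\langle\Sigma\rangle$ is quasianalytic, with $\Sigma$ countable.
Let $B$ be a $q\times q'$ matrix of class $\Q$ near $K$, and let
$v_0\in C^\infty(K)^q$. Assume that for every $m$ there is $b_m\in C^m(K)^{q'}$
such that $v_0+Bb_m$ is definable in $\R_\Q$. Then $\langle\Sigma,v_0+Bb\rangle$
is quasianalytic for all $b$ outside a meagre subset of $C^\infty(K)^{q'}$.
\end{prop}

\begin{proof}
\emph{Step 1: the exceptional set.}
Fix an operator $\Phi$. Write its variables as $\xi=(s,w)\in\R^\nu$ with
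$s\in\R$. Let $\Omega$ be the open set of smooth $b$ with $v_0+Bb\in\dom\Phi$. On
$\Omega\times\operatorname{int}I_\Phi$ put
\[\gamma_i(b,\xi)=\partial_s^i\Phi[v_0+Bb](\xi).\]
For each vector $p$ with one monomial entry and the other entries zero, let
$\partial_p$ be differentiation with respect to $b$ in the direction $p$. Let $R$
be the ring generated by the $\gamma_i$ and their iterated derivatives under the
$\partial_p$. This ring is countable. By Lemma~\ref{l:op}(1), its elements are
continuous, and smooth when $b$ is restricted to a finite-dimensional affine
space.

Given $a_0,\dots,a_\nu\in R$ and directions $p_0,\dots,p_\nu$, consider the set of
$b\in\Omega$ such that, for some $\xi$,
\[a_0(b,\xi)=\dots=a_\nu(b,\xi)=0,\qquad
\det\big(\partial_{p_j}a_i(b,\xi)\big)\ne0.\]
This set is a countable union of closed subsets of $\Omega$: confine $\xi$ to a
compact set and bound the determinant away from $0$. On any affine space
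$b+\sum\lambda_jp_j$, the conditions define a manifold of dimension $\nu$ in the
variables $(\lambda,\xi)$. Its projection to the $\lambda$-space $\R^{\nu+1}$ has
measure zero. So the set has empty interior and is meagre. We choose $b$ outside
all these sets, for all $\Phi$, and put $v=v_0+Bb$.

It suffices to prove quasianalyticity for functions of one variable, since a germ
which is flat at a point then vanishes on all short segments through that point.
So suppose that $s\mapsto\Phi[v](s,w)$ is flat at $s_0$, where $\xi_0=(s_0,w)$ is
interior to $I_\Phi$. We must show that it vanishes near $s_0$. Put
$S=S(v,\xi_0)$.

\smallskip
\emph{Step 2: flatness persists under perturbation.}
We claim that there is $N>e$ with the following property. If $p$ is a polynomial
vector which vanishes to order $N$ on $S$, and $b+p\in\Omega$, then
$\Phi[v+Bp](\cdot,w)$ is flat at $s_0$.

Let $\qq\subset R$ be the kernel of evaluation at $(b,\xi_0)$. It contains every
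$\gamma_i$. By the choice of $b$, Lemma~\ref{l:rank} applies to $\qq$ and the
$\partial_p$, with $r\le\nu$. It gives $\varphi_1,\dots,\varphi_r$, directions
$p_1,\dots,p_r$ and derivations $\theta_p$. Let $V$ be the space of polynomial
vectors of degree at most some bound, large enough for $V$ to contain
$p_1,\dots,p_r$. Near $b$, the equations $\varphi_j(\cdot,\xi_0)=0$ define a
submanifold $M$ of $b+V$, whose tangent bundle is spanned by the $\theta_p$ with
$p\in V$. Since these preserve $\qq$, the restriction of each
$\gamma_i(\cdot,\xi_0)$ to $M$ is flat at $b$.

By Lemma~\ref{l:op}(3) there is $N>e$, independent of $V$, such that
$\varphi_j(b+p,\xi_0)=\varphi_j(b,\xi_0)=0$ whenever $p$ vanishes to order $N$ on
$S$ and $b+p\in\Omega$. Let $V_N\subset V$ be the subspace defined by this
vanishing. Near $b$ we have $b+V_N\subset M$, so
$p\mapsto\gamma_i(b+p,\xi_0)$ is flat at $0\in V_N$. By Lemma~\ref{l:op}(3) again,
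it agrees on its domain in $V_N$ with a polynomial. Hence it is zero, and the
claim follows.

\smallskip
\emph{Step 3: comparison with a definable family.}
Put $d=k(N+e+1)$, and let $\|\cdot\|$ be the norm of $C^d(K)$. We use Kergin
interpolation \cite{kergin,micchelli}. Given $\beta\in C^d(K)$ and a list of $d+1$
points of $K$, there is a polynomial $p$ of degree at most $d$ such that $p-\beta$
vanishes to order $j$ at each point listed $j$ times. Micchelli's integral formula
for $p$ gives $\|p\|\le C\|\beta\|$, where $C\ge1$ depends only on $K$ and $d$, and
not on the points.

Let $X$ be the space of $\beta\in C^d(K)^{q'}$ which vanish to order $N$ on $S$.
Let $P(\tau)$ be the compact semialgebraic set of polynomial vectors in $X$ of
degree at most $d$ and norm at most $\tau$. Choose $\varepsilon>0$ such that
$v+B\beta\in\dom\Phi$ whenever $\|\beta\|\le\varepsilon$, and write
\[\Psi(\beta,s)=\Phi[v+B\beta](s,w).\]
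Suppose that $\beta_0,\beta\in X$ and $\|\beta_0\|+C\|\beta\|\le\varepsilon$. Then
\begin{equation}\label{e:interp}
\text{for each $s$ there is $p\in P(C\|\beta\|)$ with }
\Psi(\beta_0+\beta,s)=\Psi(\beta_0+p,s).
\end{equation}
To see this, interpolate $\beta$ at the points of $S$, listed $N$ times each, and
at those of $S(v+B(\beta_0+\beta),(s,w))$, listed $e+1$ times each. Complete the
list arbitrarily and apply Lemma~\ref{l:op}(3).

By Step 2, Taylor's formula and compactness, $\Psi(p,s)=O(|s-s_0|^l)$ for every
$l$, uniformly in $p\in P(\varepsilon)$. By \eqref{e:interp} with $\beta_0=0$, it
follows that for every $l$
\begin{equation}\label{e:flat}
\Psi(\beta,s)=O(|s-s_0|^l)\quad\text{uniformly for }\beta\in X,\
\|\beta\|\le\varepsilon/C.
\end{equation}

Put $\eta=\varepsilon/(2C^2)$. Choose a polynomial vector $\pi$, of any degree,
such that $\beta_0=b_d-b-\pi$ lies in $X$ and $\|\beta_0\|\le\eta$. This is
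possible because polynomials are dense in $C^d(K)$ and realize all finite jets on
$S$. The map $v+B\beta_0=v_0+Bb_d-B\pi$ is definable. By Lemma~\ref{l:op}(2), so is
\[\mu(s)=\sup\{|\Psi(\beta_0+p,s)|:p\in P(C\eta)\}.\]
Since $\eta+C\eta\le\varepsilon/C$, \eqref{e:flat} and (F1) show that $\mu$
vanishes near $s_0$. Finally, \eqref{e:interp} with $\beta=-\beta_0$ gives
\[|\Phi[v](s,w)|=|\Psi(0,s)|\le\mu(s).\qedhere\]
\end{proof}

\subsection{Division by a regular sequence}

\begin{prop}\label{p:one}
Let $\Q$ be countably generated and quasianalytic. Let $g_1,\dots,g_c\in\Q_n$ be a
regular sequence in the maximal ideal of $\R[[x]]$, and let
$f\in\Q_n\cap(g)\R[[x]]$. Then $f\in(g)\Q'_n$ for some countably generated
quasianalytic class $\Q'\supset\Q$.
\end{prop}

\begin{proof}
\emph{A smooth solution.} By Borel's lemma there is a smooth vector $a$ such that
$\phi=f-g\cdot a$ is flat at $0$. Then $\phi/|x|^2$ is smooth and flat at $0$, so
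it lies formally in the ideal $(f,g)$ at every point. By (F3),
$\phi=|x|^2(\psi_0f+g\cdot\psi)$ with $\psi_0,\psi$ smooth. Hence
\[v_0=(a+|x|^2\psi)/(1-|x|^2\psi_0)\]
is a smooth solution of $g\cdot v=f$ near $0$.

\smallskip
\emph{Smooth relations.} Let $B$ be the matrix whose columns are the Koszul
relations $g_ie_j-g_je_i$, with $B=0$ if $c=1$. Complete $g$ by linear forms to a
system of parameters $\gamma$, of colength $\mu$. For $x_0$ near $0$, the ideal
$(\gamma-\gamma(x_0))+(x-x_0)^{\mu+1}$ of $\R[[x-x_0]]$ has colength at most $\mu$,
by semicontinuity of rank. By Nakayama's lemma, $\gamma-\gamma(x_0)$ is then a
system of parameters. So at each point near $0$, the sequence $g$ is formally
regular or generates the unit ideal. In both cases its formal relations are
generated by the columns of $B$.

Let $U\ni0$ be an open box such that $f,g,v_0$ are defined, and all this holds,
near $\overline U$. By (F3), $B$ maps the smooth vectors on $U$ onto the smooth
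relations of $g$. Also by (F3), $g\cdot C^\infty(U)^c$ is closed in $C^\infty(U)$,
because formal membership at a point is a closed condition.

\smallskip
\emph{Relations of finite class.} Exhaust $U$ by compact boxes
$K=K_0\subset K_1\subset\cdots$, with $0$ interior to $K$. Let $\|\cdot\|_j$ be the
$C^j$ norm on $K_j$, and fix $m$. The open mapping theorem gives $M\ge m'\ge m$ and
a constant $C$ such that, for all $\tau>0$:
\begin{itemize}
\item a smooth relation $z$ with $\|z\|_{m'}\le\tau$ equals $Bb$ for some smooth
$b$ with $\|b\|_m\le C\tau$;
\item if $z$ is smooth and $\|g\cdot z\|_M\le\tau$, then $g\cdot z=g\cdot z'$ for
some smooth $z'$ with $\|z'\|_{m'}\le C\tau$.
\end{itemize}
Let $z$ be a relation of class $C^M$ on $U$. Choose smooth $z_j$ with
$\|z-z_j\|_M\le2^{-j}$. By the second property we can correct them to smooth
relations $\tilde z_j$ with $\|z-\tilde z_j\|_{m'}=O(2^{-j})$. Apply the first
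property to $\tilde z_0$ and to the differences $\tilde z_{j+1}-\tilde z_j$, and
sum. This gives $z=Bb$ on $K$, with $b$ of class $C^m$.

\smallskip
\emph{Conclusion.} Apply (F4) to $f$ and $g$, extended by zero outside
$\overline U$. We obtain a definable $C^M$ solution $v'$ on $U$. Then $v'-v_0$ is a
$C^M$ relation, so $v'=v_0+Bb_m$ on $K$ with $b_m$ of class $C^m$.
Proposition~\ref{p:gen} and Baire's theorem now give a smooth $b$ such that
$\Q'=\langle\Q,v_0+Bb\rangle$ is quasianalytic. Since $g\cdot(v_0+Bb)=f$, this
class is as required.
\end{proof}

\section{Proof of Theorem \ref{t}: a class satisfying {\bf (Div)}}\label{s:all}

In this section, an \emph{extension} is a larger or equal countably generated
quasianalytic class. An increasing sequence of extensions generates an extension,
since each germ of the generated class belongs to one of them.

Let $\Q$ be countably generated and quasianalytic. A \emph{division problem} of
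$\Q$ is a tuple $(f,g)$ as in Proposition~\ref{p:one}. There are uncountably many
division problems, so we solve them in families.

\begin{lem}\label{l:plus}
There is an extension $\Q^+$ of $\Q$ in which every division problem of $\Q$ has a
solution.
\end{lem}

\begin{proof}
Use the operators of \S\ref{s:op} which do not involve $v$. They provide countably
many families $(f,g)(x,w)$ as in Lemma~\ref{l:strata}, with $W$ a rational box,
such that every division problem is $(f,g)(\cdot,w_0)$ for one of these families
and some $w_0\in E$. For each family and each of its manifolds $\Lambda$, choose a
countable base of open subsets of $\Lambda$. List all these open sets as
$V_1,V_2,\dots$, each together with its family.

Put $\Q^{(0)}=\Q$. If some extension of $\Q^{(j-1)}$ contains, for every
$w\in V_j$, a germ $v$ with $g(\cdot,w)\cdot v=f(\cdot,w)$, let $\Q^{(j)}$ be such
an extension. Otherwise let $\Q^{(j)}=\Q^{(j-1)}$. Let $\Q^+$ be generated by all
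the $\Q^{(j)}$.

Consider a division problem $(f,g)(\cdot,w_0)$ with $w_0\in\Lambda$. Let
$\omega(z)$ be a local parametrization of $\Lambda$ of class $\Q$, with
$\omega(0)=w_0$. By Lemma~\ref{l:strata}, $f(x,\omega(z))$ lies in the ideal of
$\R[[x,z]]$ generated by $g(x,\omega(z))$. This sequence is regular, because
$(z,g(x,\omega(z)))$ is. Apply Proposition~\ref{p:one} to $\Q^+$, in the variables
$(x,z)$. It gives an extension of $\Q^+$ containing a solution on a neighbourhood
of $(0,0)$. Fixing $z$, we get solutions for all $w$ in some basic neighbourhood
$V_j$ of $w_0$. This extension also extends $\Q^{(j-1)}$. So the first case
occurred at step $j$, and the problem is solved in $\Q^{(j)}\subset\Q^+$.
\end{proof}

The class generated by $\Q\subset\Q^+\subset(\Q^+)^+\subset\cdots$ is an extension
of $\Q$ which satisfies {\bf (Div)}. Theorem~\ref{t} therefore follows from
Proposition~\ref{p}, of which one implication remains to be proved.

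\section{The implication {\bf (Div)} $\Rightarrow$ {\bf (iii)}}\label{s:ploski}

Let $\Q$ be any quasianalytic class satisfying {\bf (Div)}. Fix $n$ and put
$F=\R[[x]]$. We solve the equations modulo ideals of smaller and smaller height.
Reduction modulo powers of local parameters is familiar from the proofs of
Popescu's theorem \cite{popescu,swan}. The correction step is Tougeron's form of
the implicit function theorem \cite[Ch.~III]{tou72}.

\subsection{Charts}
A \emph{chart} is a tuple $\hat t\in F^s$ such that the homomorphism
\[\ev:\OO=\R[[t-\hat t(0)]]\to F,\qquad\phi\mapsto\hat\phi=\phi(\hat t),\]
is surjective. Germs of class $\Q$ at $\hat t(0)$ are regarded as elements of
$\OO$. For a prime $\pp\subset F$, we write $\OO_\pp$ for the localization of
$\OO$ at $\ev^{-1}(\pp)$.

A \emph{refinement} is a chart $\hat t'$ together with a map germ $T$ of class
$\Q$ at $\hat t'(0)$ such that $T(\hat t')=\hat t$. Refinements can be composed.
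We pull back elements and ideals by $T$, and usually keep their names. This does
not change $\hat\phi$, and relations in $\OO$ or in $\OO_\pp$ persist. To
\emph{adjoin} finitely many elements of $F$ means to append them to $\hat t$ as the
values of new coordinates. This is a refinement in which $T$ is a projection.

\begin{lem}\label{l:ci}
Let $g_1,\dots,g_c\in\OO$, and suppose that $(\hat g)$ is a proper ideal of height
$c$. Then $g$ is a regular sequence. An element of $\OO$ lies in $(g)$ as soon as
it lies in $(g)\OO_\pp$ for every minimal prime $\pp$ of $(\hat g)$.
\end{lem}

\begin{proof}
The kernel of $\ev$ is generated by $s-n$ elements. So $\dim\OO/(g)\le s-c$, and
$g$ is regular. Every associated prime $\mathfrak r$ of $(g)$ has
$\dim\OO/\mathfrak r=s-c$, whence $\dim F/\ev(\mathfrak r)\ge n-c$. Thus
$\ev(\mathfrak r)$ lies in a minimal prime $\pp$ of $(\hat g)$. Membership in $(g)$
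can be tested at the associated primes, so the last assertion follows.
\end{proof}

\subsection{Equations with independent differentials}
We recall the Jacobian criterion. Let $A=\R[[v]][y]$, with finitely many variables,
and let $\PP$ be a prime of $A$. Then the Jacobian matrix of the elements of $\PP$
has rank $\operatorname{ht}\PP$ modulo $\PP$. Equivalently, the partial derivatives
define an injective linear map on $\PP A_\PP/\PP^2A_\PP$.

Indeed, when there is no $y$, use a Noether normalization of $A/\PP$ by some of the
variables, after a linear change. The minimal polynomials of the remaining
variables give the required rank. In general, combine this case for
$\PP\cap\R[[v]]$ with the criterion for polynomials over its residue field, which
has characteristic zero. The resulting matrix is block triangular.

\begin{lem}\label{l:smooth}
Let $\pp\subset F$ be a prime of height $c$. Consider a chart with coordinates
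$t=(u,v)$, where $\hat u_1,\dots,\hat u_c\in\pp$ generate $\pp F_\pp$. Let $k\ge2$,
$\uu=(u_1^k,\dots,u_c^k)$ and $\hat\uu=\ev(\uu)$. Let $G$ be a finite set of germs
of class $\Q$ with $\hat G=0$. After adjoining finitely many elements, there are
germs $H_1,\dots,H_r$ of class $\Q$ such that:
\begin{itemize}
\item[$(\alpha)$] $\hat H_i\in\hat\uu$ for all $i$;
\item[$(\beta)$] the Jacobian matrix of $H$ with respect to the coordinates other
than $u$, evaluated in $F$, has rank $r$ modulo $\pp$;
\item[$(\gamma)$] $G\subset((H)+\uu)\OO_\pp$.
\end{itemize}
\end{lem}

\begin{proof}
In this proof, $\alpha$ ranges over $\{0,\dots,k-1\}^c$.

\smallskip
\emph{A coefficient field.} Put $\Gamma=F_\pp/\hat\uu F_\pp$. By the Jacobian
criterion, $\hat u$ together with $n-c$ of the $x_j$ has a Jacobian matrix which is
invertible over $F_\pp$. The dual vector fields give commuting derivations
$D_1,\dots,D_c\in\sum_jF_\pp\,\partial/\partial x_j$ with $D_i\hat u_j=\delta_{ij}$.
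By Leibniz's rule,
\[\sigma(a)=\sum_\alpha\frac{(-\hat u)^\alpha D^\alpha a}{\alpha!}\]
is a ring homomorphism $F_\pp\to\Gamma$. It kills $\hat u$ and lifts the residue
map. So its image $\kappa$ is a coefficient field of $\Gamma$. Since $\Gamma$ has
length $k^c$, the $\hat u^\alpha$ form a basis of $\Gamma$ over $\kappa$. Write
\[\hat v=\sigma(\hat v)+\sum_{\alpha\ne0}\eta_\alpha\hat u^\alpha
\quad\text{in }\Gamma,\]
where the vectors $\eta_\alpha$ have entries in $\kappa$. The $D_i$ obey the chain
rule for formal composition. So for every $\phi\in\R[[v-\hat v(0)]]$ we have, with
a finite sum in $\Gamma$,
\begin{equation}\label{e:chain}
\sigma(\phi(\hat v))=\sum_\beta\frac{(\partial^\beta\phi)(\hat v)}{\beta!}
\,(\sigma(\hat v)-\hat v)^\beta.
\end{equation}

\smallskip
\emph{Equations for the coefficients.} Introduce vectors of variables $y_\alpha$,
$\alpha\ne0$, each of the same length as $v$. Put $A=\R[[v-\hat v(0)]][y]$. Let
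$R\subset A$ consist of the polynomials in $y$ with coefficients of class $\Q$. Put
\[\tilde A=A[u]/\uu=(\OO/\uu)[y],\]
and extend evaluation to $\ev:\tilde A\to\Gamma$ by $y_\alpha\mapsto\eta_\alpha$.
Let $\phi\mapsto\phi^\sharp$ be the automorphism of $\tilde A$ which fixes $u,y$
and substitutes $v-\sum y_\alpha u^\alpha$ for $v$. It is given by finite Taylor
expansions, and it is the identity modulo $(u)$.

By \eqref{e:chain}, the map $\phi\mapsto\ev(\phi^\sharp)$ sends $A$ into $\kappa$.
Let $\PP\subset A$ be its kernel. The prime $\tilde\PP=\PP+(u)$ of $\tilde A$ is the
inverse image under $\ev$ of the maximal ideal of $\Gamma$.

For $\psi\in G$, expand $\psi(u,v+\sum y_\alpha u^\alpha)=\sum\psi_\alpha u^\alpha$
in $\tilde A$. Then $\psi_\alpha\in R$ and
$\psi=\sum\psi_\alpha^\sharp u^\alpha$. Evaluating gives
$\sum\ev(\psi_\alpha^\sharp)\hat u^\alpha=0$, with coefficients in $\kappa$. So
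every $\psi_\alpha$ lies in $\qq=\PP\cap R$.

\smallskip
\emph{Local generators.} Apply Lemma~\ref{l:rank} to $\qq\subset R$ and the partial
derivatives in $(v,y)$. The resulting $\varphi_1,\dots,\varphi_r$ have independent
differentials modulo $\PP$. So $\bar A=A_\PP/(\varphi)$ is a regular local ring,
with maximal ideal $\mathfrak n$, say. The $\theta_j$ act on $\bar A$ and preserve
the ideal $\qq\bar A\subset\mathfrak n$.

Suppose that $\phi\in\PP A_\PP$ and that all $\theta_j\phi$ lie in $\PP A_\PP$.
Then, modulo $\PP$, $d\phi$ is a combination of the $d\varphi_i$. By the Jacobian
criterion, $\phi\in(\varphi)+\PP^2A_\PP$. Thus the $\theta_j$ span the dual of
$\mathfrak n/\mathfrak n^2$. Suitable combinations of them therefore act on initial
forms as the partial derivatives with respect to a regular system of parameters. In
characteristic zero, one of these lowers the order of any given nonzero element of
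$\mathfrak n$. Taking an element of least order shows that $\qq\bar A=0$.

It follows that $G\subset(\varphi^\sharp)\tilde A_{\tilde\PP}$. Also,
$\ev(\varphi_i^\sharp)=0$.

\smallskip
\emph{Clearing denominators.} Write $\eta_\alpha=\hat w_\alpha/\hat h$ in $\Gamma$,
with $\hat w_\alpha$ a vector over $F$ and $\hat h\in F\smallsetminus\pp$. We may
arrange that $\hat h\,(\hat\uu F_\pp\cap F)\subset\hat\uu$. Adjoin the
$\hat w_\alpha$ and $\hat h$. Represent $\varphi_i^\sharp$ as a combination of the
$u^\alpha$ with coefficients in $R$. Let $d$ bound the degrees in $y$, and set
\[H_i=h^{d+1}\varphi_i^\sharp(u,v,w/h).\]
These germs are of class $\Q$, and the extra factor $h$ gives $(\alpha)$. Since
$\varphi^\sharp\equiv\varphi$ modulo $(u)$, the derivatives in $(v,w)$ give
$(\beta)$. The substitution $y=w/h$ is compatible with evaluation, so it defines a
homomorphism $\tilde A_{\tilde\PP}\to\OO_\pp/\uu\OO_\pp$. This gives $(\gamma)$.
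\end{proof}

\subsection{The induction}
We give the unit ideal infinite height.

\begin{prop}\label{p:ind}
In any chart, let $\fa\subset\OO$ be generated by finitely many germs of class
$\Q$. Let $G$ be a finite set of germs of class $\Q$ with $\hat G\subset\ev(\fa)$.
Then $G\subset\fa$ after a refinement.
\end{prop}

\begin{proof}
If $\ev(\fa)=F$, then $\fa=\OO$. Otherwise we use descending induction on
$c=\operatorname{ht}\ev(\fa)\le n$, for all charts at once.

\smallskip
\emph{Step 1: reduction to one prime.}
Adjoin coefficients expressing $\hat G$ in terms of the generators of $\ev(\fa)$,
and subtract the corresponding elements of $\fa$ from $G$. We may thus assume
$\hat G=0$. Choose real linear combinations $g_1,\dots,g_c$ of the generators of
$\fa$ such that $(\hat g)$ has height $c$. By Lemma~\ref{l:ci}, it is enough to
obtain $G\subset(g)\OO_\pp$ for each minimal prime $\pp$ of $(\hat g)$. Such an
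inclusion persists under refinement, so we can treat these primes one after
another. Fix one of them, $\pp$. It has height $c$.

By prime avoidance, choose $\hat u_1,\dots,\hat u_c\in\pp$ which generate an ideal
of height $c$ in $F$ and generate $\pp F_\pp$. Let $\pp,\pp_1,\dots,\pp_\nu$ be the
minimal primes of $(\hat u)$. Choose $k\ge2$ with
$\hat u_i^{k-1}\in(\hat g)F_\pp$ for all $i$. Put
$\hat\uu=(\hat u_1^k,\dots,\hat u_c^k)$, an ideal without embedded primes. Choose
\[\hat\varepsilon\in\hat\uu F_\pp\cap F,\qquad
\hat\varepsilon\notin\pp_1\cup\dots\cup\pp_\nu;\]
a high power of an element of $\pp\smallsetminus\bigcup\pp_j$ will do. There are
relations
\[\hat e\,\hat u_i^{k-1}=\sum_j\hat b_{ij}\hat g_j,\qquad
\hat e\,\hat\varepsilon=\sum_i\hat b_i\hat u_i^k\]
in $F$, with $\hat e\notin\pp$. Adjoin
$\hat u,\hat\varepsilon,\hat e,\hat b_{ij},\hat b_i$, and add to $G$ the germs
\[eu_i^{k-1}-\sum_j b_{ij}g_j\qquad\text{and}\qquad
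e\varepsilon-\sum_i b_iu_i^k.\]
Put $\uu=(u_1^k,\dots,u_c^k)$. It now suffices to obtain
\begin{equation}\label{e:goal}
G\subset\uu\OO_\pp.
\end{equation}
Indeed, \eqref{e:goal} gives $u_i^{k-1}\in((g)+\uu)\OO_\pp$ for all $i$. By
Nakayama's lemma $u_i^{k-1}\in(g)\OO_\pp$, so $G\subset(g)\OO_\pp$. (When $c=0$,
the tuples $g,u$ are empty, $\pp=0$ and $\hat\varepsilon=0$.)

\smallskip
\emph{Step 2: a Jacobian determinant.}
Take $H=(H_1,\dots,H_r)$ from Lemma~\ref{l:smooth}. If $r=0$, then \eqref{e:goal}
already holds. Otherwise adjoin coordinates $z_1,\dots,z_r$ with $\hat z=0$, and
replace $H_i$ by $H_i+\varepsilon z_i$. Properties $(\alpha)$ and $(\beta)$
persist. So does $(\gamma)$, by Nakayama's lemma, because $\varepsilon$ belongs to
the old ideal $((H)+\uu)\OO_\pp$ and the $z_i$ lie in the maximal ideal of
$\OO_\pp$. The derivatives in $z$ show that $(\beta)$ now holds also modulo each
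$\pp_j$.

Let $M$ be a general real matrix with $r$ columns and one row for each coordinate,
the rows indexed by $u$ being zero. Put $J=dH\cdot M$ and $\delta=\det J$. Since
$\R$ is infinite, we can choose $M$ so that $\hat\delta$ lies in none of
$\pp,\pp_1,\dots,\pp_\nu$. Then $\hat\delta$ is a nonzerodivisor modulo $\hat\uu$,
and $\hat\uu+(\hat\delta^2)$ has height greater than $c$.

Let $t$ denote all the present coordinates, and let $J^*$ be the adjugate of $J$.
Taylor's formula, obtained by division by coordinates, gives
\[H(t+\delta MJ^*\omega)=H(t)+\delta(t)^2\big(\omega+\rho(t,\omega)\big),\]
where $\rho$ is of class $\Q$ and vanishes to order $2$ on $\{\omega=0\}$. Solve
$\omega+\rho(t,\omega)=-a$ for $\omega=\omega(t,a)$ by the implicit function
theorem. We obtain a germ $\mathcal N(t,a)=t+\delta MJ^*\omega(t,a)$ of class $\Q$
at $(\hat t(0),0)$ such that
\begin{equation}\label{e:newton}
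\mathcal N(t,0)=t,\qquad u\circ\mathcal N=u,\qquad
H(\mathcal N(t,a))=H(t)-\delta(t)^2a.
\end{equation}

\smallskip
\emph{Step 3: correction.}
By $(\alpha)$, the induction hypothesis applies to $H$ and the ideal
$\uu+(\delta^2)$. It gives a refinement $(\hat t',T)$ after which
$H\subset\uu+(\delta^2)$. Either $\delta\circ T$ is a unit, or the pullbacks of
$u_1^k,\dots,u_c^k,\delta^2$ form a regular sequence, by Lemma~\ref{l:ci}. Using
{\bf (Div)} in the second case, we can write
\[H\circ T=(\delta\circ T)^2a+\sum_i(u_i\circ T)^k\,a_i\]
with vectors $a,a_i$ of class $\Q$.

Evaluation shows that the entries of $\hat\delta^2\hat a$ lie in $\hat\uu$. Hence
so do those of $\hat a$. Adjoin coefficients expressing this, subtract from $a$ the
corresponding combination of the $(u_i\circ T)^k$, and modify the $a_i$
accordingly. We may thus assume $\hat a=0$.

Put $T'=\mathcal N(T,a)$. By \eqref{e:newton},
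$T'(\hat t')=\mathcal N(\hat t,0)=\hat t$, so $(\hat t',T')$ is a refinement.
Moreover $u\circ T'=u\circ T$, and
\[H\circ T'=H\circ T-(\delta\circ T)^2a=\sum_i(u_i\circ T')^k\,a_i.\]
So $H\subset\uu$ after this refinement, and $(\gamma)$ gives \eqref{e:goal}.
\end{proof}

\subsection{End of the proof}
Let $\hat y$ be a formal solution of a system $G(x,y)$ of class $\Q$. Apply
Proposition~\ref{p:ind} to the chart $(x,\hat y)$ and the ideal $\fa=0$. We obtain a
chart $\hat t'$ and a map germ $(X,Y)$ of class $\Q$ with
\[X(\hat t')=x,\qquad Y(\hat t')=\hat y,\qquad G(X,Y)=0.\]
The last identity holds for Taylor series, hence for germs by quasianalyticity. The
first shows that $X$ is a submersion. After a change of coordinates of class $\Q$,
we may assume that $t'=(x,z)$ is centred at $0$ and that $X(x,z)=x$. Then
$\hat t'=(x,\hat z)$ with $\hat z(0)=0$, and we have {\bf (iii)}. This completes the
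proofs of Proposition~\ref{p} and Theorem~\ref{t}. \qed

\begin{thebibliography}{BCM21}

\bibitem[Art68]{artin}
M. Artin, \emph{On the solutions of analytic equations},
Invent. Math. 5 (1968), 277--291.

\bibitem[Bah06]{bahloul}
R. Bahloul, \emph{Polyn\^ome de Bernstein-Sato g\'en\'erique local},
J. Math. Soc. Japan 58 (2006), 595--616.

\bibitem[BBB17]{bbb}
A. Belotto da Silva, I. Biborski, E. Bierstone,
\emph{Solutions of quasianalytic equations},
Selecta Math. (N.S.) 23 (2017), 2523--2552.

\bibitem[BK26]{bk}
A. Belotto da Silva, A. Kiro,
\emph{Division and noetherianity in quasianalytic Denjoy-Carleman classes},
preprint arXiv:2610.40265 (2026).

\bibitem[BCM21]{bcm}
E. Bierstone, J.-B. Campesato, P. D. Milman,
\emph{$C^m$ solutions of semialgebraic or definable equations},
Adv. Math. 385 (2021), 107777; arXiv:2010.13815.

\bibitem[BM87]{bm87}
E. Bierstone, P. D. Milman, \emph{Relations among analytic functions I, II},
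Ann. Inst. Fourier (Grenoble) 37 (1987), no. 1, 187--239; no. 2, 49--77.

\bibitem[BM04]{bm04}
E. Bierstone, P. D. Milman,
\emph{Resolution of singularities in Denjoy-Carleman classes},
Selecta Math. (N.S.) 10 (2004), 1--28.

\bibitem[BM17]{bm17}
E. Bierstone, P. D. Milman,
\emph{Malgrange division by quasianalytic functions},
J. London Math. Soc. (2) 95 (2017), 725--741.

\bibitem[Bj\"o79]{bjork}
J.-E. Bj\"ork, \emph{Rings of differential operators}, North-Holland, 1979.

\bibitem[Chi76]{childress}
C. L. Childress, \emph{Weierstrass division in quasianalytic local rings},
Canad. J. Math. 28 (1976), 938--953.

\bibitem[ES08]{es}
A. Elkhadiri, H. Sfouli,
\emph{Weierstrass division theorem in quasianalytic local rings},
Studia Math. 185 (2008), 83--86.

\bibitem[Ker80]{kergin}
P. Kergin, \emph{A natural interpolation of $C^K$ functions},
J. Approx. Theory 29 (1980), 278--293.

\bibitem[LG10]{legal}
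O. Le Gal, \emph{A generic condition implying o-minimality for restricted
$C^\infty$-functions},
Ann. Fac. Sci. Toulouse Math. (6) 19 (2010), 479--492.

\bibitem[LGR09]{lgr}
O. Le Gal, J.-P. Rolin, \emph{An o-minimal structure which does not admit
$C^\infty$ cellular decomposition},
Ann. Inst. Fourier (Grenoble) 59 (2009), 543--562.

\bibitem[Mic80]{micchelli}
C. A. Micchelli, \emph{A constructive approach to Kergin interpolation in
$\R^k$: multivariate B-splines and Lagrange interpolation},
Rocky Mountain J. Math. 10 (1980), 485--497.

\bibitem[Mil95]{miller}
C. Miller, \emph{Infinite differentiability in polynomially bounded o-minimal
structures}, Proc. Amer. Math. Soc. 123 (1995), 2551--2555.

\bibitem[PR14]{pr}
A. Parusi\'nski, J.-P. Rolin, \emph{A note on the Weierstrass preparation
theorem in quasianalytic local rings},
Canad. Math. Bull. 57 (2014), 614--620.

\bibitem[P\l o74]{ploski}
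A. P\l oski, \emph{Note on a theorem of M. Artin},
Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 22 (1974), 1107--1109.

\bibitem[Pop86]{popescu}
D. Popescu, \emph{General N\'eron desingularization and approximation},
Nagoya Math. J. 104 (1986), 85--115.

\bibitem[RSW03]{rsw}
J.-P. Rolin, P. Speissegger, A. J. Wilkie,
\emph{Quasianalytic Denjoy-Carleman classes and o-minimality},
J. Amer. Math. Soc. 16 (2003), 751--777.

\bibitem[Swa98]{swan}
R. G. Swan, \emph{N\'eron-Popescu desingularization},
Algebra and geometry (Taipei, 1995), 135--192, Int. Press, 1998.

\bibitem[Thi08]{thilliez}
V. Thilliez, \emph{On quasianalytic local rings},
Expo. Math. 26 (2008), 1--23.

\bibitem[Tou72]{tou72}
J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\bibitem[Tou76]{tou76}
J.-C. Tougeron, \emph{Solutions d'un syst\`eme d'\'equations analytiques
r\'eelles et applications},
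Ann. Inst. Fourier (Grenoble) 26 (1976), no. 3, 109--135.

\end{thebibliography}
\end{document}
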